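\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\def\R{\mathbb R}
\def\Sph{\mathbb S}
\def\Dom{\mathcal D}
\def\F{\mathcal F}
\def\Haus{\mathcal H}
\def\Cau{\mathcal C}
\def\Cl{\mathrm{Cl}}
\def\reg{\mathrm{reg}}
\def\eps{\varepsilon}

\begin{document}

\title[Dirac operators on singular minimal hypersurfaces]{Dirac operators on singular minimal hypersurfaces: self-adjointness and index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
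We prove the Atiyah--Singer theorem for the Dirac operator on singular area-minimizing hypersurfaces, $\mu$-bubbles, isoperimetric boundaries, and minimal hypersurfaces of finite index in spin manifolds. There is no restriction on the dimension and no hypothesis on the structure of the singularities. The Dirac operator of the regular part is shown to be essentially self-adjoint with compact resolvent, and to define the same $KO$-homology class of the ambient manifold as any smooth cobordant hypersurface. The main technical result is that the symmetric part of the Cauchy integral gives an odd invertible perturbation of the Dirac operator of a singular boundary. It follows that the obstructions of Lichnerowicz, Hitchin, Rosenberg, and Llarull hold on singular stable hypersurfaces, where one singular point has the effect of a strict curvature inequality.
\end{abstract}

\maketitle

\section{Introduction}

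Hypersurfaces that minimize area in a Riemannian manifold $M$ of dimension $n+1$ are in general smooth only off a closed set of dimension at most $n-7$. By a \emph{hypersurface} we shall therefore mean a compact set $\Sigma\subset M$ whose regular part $\Sigma_\reg$, the set of points near which $\Sigma$ is a smooth embedded submanifold of dimension $n$, is dense in $\Sigma$. The singular set is $Z=\Sigma\setminus\Sigma_\reg$. We take $n\ge3$ and assume throughout that $\Sigma$ is two-sided in the following sense: after $M$ is replaced by a neighborhood of $\Sigma$,
\[
M\setminus\Sigma=M_+\sqcup M_-,\qquad M_\pm\text{ open},\quad \partial M_+=\partial M_-=\Sigma .
\]
On $\Sigma_\reg$ let $\nu$ be the unit normal pointing out of $M_+$, let $A=\nabla\nu$ be the shape operator, and let $H$ be its trace.

We are interested in three classes of hypersurfaces.
\begin{enumerate}[(I)]
\item \emph{Area minimizers and $\mu$-bubbles.} The set $M_+$ has finite perimeter and, for some $h\in C^\infty(M)$, minimizes $\mathrm{Per}(U)-\int_Uh$ with respect to modifications in small balls.
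\item \emph{Isoperimetric boundaries.} $\Sigma$ bounds a region of least perimeter for its volume in a closed manifold.
\item \emph{Minimal hypersurfaces of finite index.} $\Sigma$ has finite volume and is stationary as a varifold, $\Haus^{n-2}(Z)=0$, and the second variation of area has finite index on $C_c^\infty(\Sigma_\reg)$. Here we put $h=0$.
\end{enumerate}
The analysis uses only the following properties, which all three classes have by Proposition~\ref{Admissible}.

\begin{definition}
A hypersurface is \emph{admissible} if there are $C,\theta,r_0>0$ such that:
\begin{enumerate}
\item[(A1)] $H$ is bounded, and $\int|A|^2f^2\le2\int|\nabla f|^2+C\int f^2$ for all $f\in C_c^\infty(\Sigma_\reg)$;
\item[(A2)] $Z$ is empty or has upper Minkowski dimension less than $n-5$;
\item[(A3)] if $x\in\Sigma$ and $r\le r_0$, then $\Sigma\cap B_r(x)$ has volume at most $Cr^n$ and contains, in normal coordinates at $x$, the graph of a $1$-Lipschitz function over an $n$-disc of radius $\theta r$.
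\end{enumerate}
\end{definition}

Suppose that $M$ is spin. Then so is $\Sigma_\reg$. Let $S$ be its real $\Cl_n$-linear spinor bundle or its complex spinor bundle, see \cite{LM}, and let $E\to M$ be a real, respectively complex, vector bundle with a metric connection. The twisted Dirac operator
\[
D_E:C_c^\infty(\Sigma_\reg;S\otimes E)\subset L^2\to L^2
\]
is symmetric. Its closure has domain $\Dom_{\min}$, and its adjoint has domain
\[
\Dom_{\max}=\{\phi\in L^2:D_E\phi\in L^2\}.
\]
Since $\Sigma_\reg$ is incomplete, two questions must be answered before $D_E$ can be put to use. One is whether a boundary condition at $Z$ is needed to obtain a self-adjoint Fredholm operator. The other is whether $Z$ contributes to the index. The answer to the first is the following, in which $H^1_0$ is the closure of $C_c^\infty$ in the norm $\|\phi\|+\|\nabla\phi\|$.

\begin{theorem}\label{ThmA}
If $\Sigma$ is admissible, then $\Dom_{\max}=\Dom_{\min}=H^1_0$. Both $D_E$ and $D_E^2$ are essentially self-adjoint, and $D_E$ has compact resolvent. The number of its eigenvalues in $(-\lambda,\lambda)$ is asymptotic to
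\[
(2\pi)^{-n}\omega_n\,\mathrm{rank}(S\otimes E)\vol(\Sigma)\,\lambda^n,
\]
where $\omega_n$ is the volume of the unit ball in $\R^n$.
\end{theorem}

This is proved in Section~\ref{Domains}.

\smallskip
By Theorem~\ref{ThmA} the untwisted $\Cl_n$-linear operator defines a class $[D]\in KO_n(\Sigma)$. Call a closed smooth hypersurface $N\subset M_+$ \emph{cobordant} to $\Sigma$ if $N\sqcup\Sigma$ is the boundary of a relatively compact open set $\Omega\subset M_+$ that lies on one side of $N$. Such $N$ exist in every neighborhood of $\Sigma$: take the part in $M_+$ of the boundary of a smooth compact neighborhood. The normal pointing into $\Omega$ gives $N$ a spin structure, hence a fundamental class $[N]$.

\begin{theorem}\label{ThmB}
If $\Sigma$ is admissible and $N$ is cobordant to $\Sigma$, then $[D]$ and $[N]$ have the same image in $KO_n(M)$. In particular, the Clifford index of $D$ is $\alpha(N)$, and for $n$ even and $E$ complex,
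\begin{equation}\label{IndexFormula}
\ind D_E^+=\int_{\Sigma_\reg}\hat A(TM)\ch(E).
\end{equation}
\end{theorem}

Here $KO_n(M)$ is homology with compact supports, and $M$ may be any neighborhood of $\Sigma$. The proof requires no model for the singularities. On the boundary $Y=N\sqcup\Sigma$ of $\Omega$ we consider the Cauchy singular integral $K$ of an ambient Dirac operator, and put $V=\frac12(K+K^*)$. Green's formula shows that $V$ is odd and that $\|V\phi\|\ge\frac12\|\phi\|$. The Bochner formula, integrated over both sides of $Y$, gives $\langle D\phi,V\phi\rangle\ge-C\|\phi\|^2$. This step involves the mean curvature of $Y$, which is bounded, and not the full shape operator. Both computations are elementary if $\phi$ is supported away from $Z$, since its Cauchy integral is then smooth near $Z$, and by Theorem~\ref{ThmA} such $\phi$ form a core. Thus $D+tV$ is invertible for large $t$, and the indices of $N$ and $\Sigma$ agree. In Section~\ref{Index} we deduce Theorem~\ref{ThmB} from the precise statement, Theorem~\ref{Perturbation}, whose proof occupies Section~\ref{Cauchy}. Section~\ref{Variational} deals with admissibility.

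\smallskip
A hypersurface of class (I) or (III) is \emph{stable} if
\begin{equation}\label{Stability}
\int|\nabla f|^2\ge\int\bigl(|A|^2+\Ric(\nu,\nu)+\partial_\nu h\bigr)f^2,\qquad f\in C_c^\infty(\Sigma_\reg).
\end{equation}
Let $R_M$ be the scalar curvature of $M$, let $F^E$ be the curvature of $E$, and let $e_1,\dots,e_n$ be an orthonormal frame of $\Sigma_\reg$. Put
\[
\sigma=R_M+\tfrac{n+1}{n}h^2+2\partial_\nu h,\qquad \F^E=\sum_{i<j}e_ie_j\otimes F^E(e_i,e_j).
\]
The next two statements are proved in Section~\ref{Scalar}. Their hypotheses are non-strict inequalities, imposed only along $\Sigma_\reg$.

\begin{theorem}\label{ThmC}
Let $\Sigma$ be stable, with $\Sigma_\reg$ connected and $Z\ne\emptyset$. If $\sigma+4\F^E\ge0$, then $D_E$ is invertible.
\end{theorem}

\begin{corollary}\label{CorD}
Let $\Sigma$ be as in Theorem~\ref{ThmC}, let $M$ be connected, and let $N$ be cobordant to $\Sigma$.
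\begin{enumerate}
\item If $\sigma\ge0$, then the Rosenberg index of $N$ in $KO_n(C^*_{\max}\pi_1M)$ vanishes. In particular $\alpha(N)=0$.
\item If $u:M\to\Sph^n$ is smooth and $\sigma\ge n(n-1)\,|\Lambda^2d(u|_{\Sigma_\reg})|$, with the operator norm, then $u|_N$ has degree zero.
\end{enumerate}
\end{corollary}

For example, a stable minimal hypersurface with connected regular part and $\hat A(N)\neq0$, along which $R_M\ge0$, has no singular points.

\medskip
The use of stable hypersurfaces in scalar curvature geometry is due to Schoen and Yau \cite{SY79}. Gromov has asked whether their method and that of the Dirac operator can be unified, and whether the basic results extend to singular spaces \cite[Section~5.5]{GrBilliards}. He has also argued that singularities ought to strengthen the first method rather than weaken it \cite{GrFour}. These questions are broad. The part we settle is whether index theory is available on the singular hypersurfaces themselves.

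Index theorems for Dirac operators on singular spaces, such as those of Chou \cite{Chou} and of Albin and Gell-Redman \cite{AGR}, assume a conical or iterated wedge structure. A stable minimal hypersurface need not have one, since its singular set can be an arbitrary closed subset of a Euclidean space; see Simon \cite{Simon}, and Liu \cite{Liu} for minimizers. To our knowledge neither self-adjointness nor an index formula was known without such a structure. Theorem~\ref{ThmA} has no analogue for the de Rham complex, which by Cheeger's work \cite{Cheeger} needs an ideal boundary condition already on the Simons cone.

Other ways of passing through the singularities are the minimal slicings of Schoen and Yau \cite{SY17}, Lohkamp's potential theory for scalar operators \cite{Lohkamp}, and the conformal blow-up of the singular set used by Brendle and Wang \cite{BW}, Bi and Zhu \cite{BZ}, and Wang, Wang, Xie, and Zhu \cite{WWXZ}. These need no spin structure, and they do not give an index theorem on $\Sigma$. Dirac operators on the ambient manifold, as in Zeidler \cite{Zeidler}, detect the Rosenberg index of $N$, but require a curvature bound on a band around it. Cauchy integrals and Toeplitz operators on uniformly rectifiable boundaries were studied by Mitrea, Mitrea, and Taylor \cite{MMT}. For smooth boundaries, the derivation of cobordism invariance from Cauchy data is classical \cite{BBW}.

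\section{Preliminaries}

In this section and the next, $\Sigma$ is admissible and $D=D_E$. Inner products are real, by taking real parts if necessary, and $\Delta=\operatorname{div}\nabla$. Inequalities for $f\in C_c^\infty(\Sigma_\reg)$ extend to compactly supported Lipschitz functions. We will apply them to $f=|\phi|$, using Kato's inequality $|\nabla|\phi||\le|\nabla\phi|$.

Embed a neighborhood of $\Sigma$ isometrically in a Euclidean space. By (A1) the mean curvature vector $\vec H$ of $\Sigma_\reg$ in that space is bounded. The inequality of Michael and Simon \cite{MS} therefore gives
\begin{equation}\label{Sobolev}
\|f\|_{L^{2n/(n-2)}}^2\le C\bigl(\|\nabla f\|^2+\|f\|^2\bigr),\qquad f\in C_c^\infty(\Sigma_\reg).
\end{equation}

\begin{lemma}\label{Compact}
The inclusion $H^1_0\to L^2$ is compact, for functions and for sections of $S\otimes E$.
\end{lemma}

\begin{proof}
By \eqref{Sobolev} and H\"older's inequality, $\int_O|\phi|^2\le C\vol(O)^{2/n}\|\phi\|_{H^1}^2$ for open $O\subset\Sigma_\reg$. Since $\Sigma_\reg$ has finite volume, there are $O$ with compact complement and arbitrarily small volume. On the complement Rellich's theorem applies.
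\end{proof}

The Lichnerowicz formula and the Gauss equation read
\begin{gather}
\|D\phi\|^2=\|\nabla\phi\|^2+\tfrac14\int R_\Sigma|\phi|^2+\langle\F^E\phi,\phi\rangle,\qquad\phi\in C_c^\infty,\label{Lich}\\
R_\Sigma=R_M-2\Ric(\nu,\nu)+H^2-|A|^2.\label{Gauss}
\end{gather}
Here $\F^E$ is bounded because $E$ is a bundle on $M$, and $R_\Sigma\ge-|A|^2-C$. With (A1) we obtain
\begin{equation}\label{Garding}
\tfrac12\|\nabla\phi\|^2\le\|D\phi\|^2+C\|\phi\|^2,\qquad\phi\in C_c^\infty.
\end{equation}
Consequently $\Dom_{\min}=H^1_0$.

\section{The minimal and maximal domains}\label{Domains}

We may assume $Z\ne\emptyset$. Let $\rho(x)$ be the Euclidean distance from $x$ to $Z$. Functions like the $G$ in the next proof are used for conformal blow-up by Brendle and Wang \cite{BW}, who follow Bi, Hao, He, Shi, and Zhu.

\begin{lemma}\label{Weight}
There is a smooth function $w>0$ on $\Sigma_\reg$ such that $w\le C\rho$, $|\nabla w|\le C$, and
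\begin{equation}\label{Hardy}
\frac94\int\frac{|\nabla w|^2}{w^2}f^2\le\int|\nabla f|^2+C\int f^2,\qquad f\in C_c^\infty(\Sigma_\reg).
\end{equation}
\end{lemma}

\begin{proof}
Choose $d<n-5$ larger than the upper Minkowski dimension of $Z$, and let $s=d+3<n-2$. Fix an integer $k_0$ with $\rho\le2^{-k_0}$ on $\Sigma$. For $k\ge k_0$ let $Z_k$ be a maximal $2^{-k}$-separated subset of $Z$. Then $\sum_k2^{-kd}\#Z_k<\infty$, so
\[
G(x)=\sum_{k\ge k_0}2^{-kd}\sum_{y\in Z_k}|x-y|^{-s}
\]
is smooth on $\Sigma_\reg$. Termwise differentiation gives $|\nabla G|\le sG/\rho$. If $2^{-k-1}<\rho(x)\le2^{-k}$, there is $y\in Z_k$ with $|x-y|\le3\rho(x)$. Hence $G\ge\rho^d(3\rho)^{-s}=3^{-s}\rho^{-3}$.

With $r=|x-y|$ we have on $\Sigma_\reg$
\begin{align*}
\Delta r^{-s}&=s\,r^{-s-2}\bigl((s+2)|\nabla r|^2-n-\langle x-y,\vec H\rangle\bigr)\\
&\le s\,r^{-s}\bigl(-(n-2-s)r^{-2}+|\vec H|\,r^{-1}\bigr)\le Cr^{-s},
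\end{align*}
where $C$ is independent of $y$. Thus $\Delta G\le CG$. Integration by parts gives
\[
0\le\int\bigl|\nabla f-\tfrac12f\nabla\log G\bigr|^2=\int|\nabla f|^2+\frac12\int\frac{\Delta G}{G}f^2-\frac14\int|\nabla\log G|^2f^2 .
\]
This yields \eqref{Hardy} for $w=G^{-1/3}$. The lower bound for $G$ gives $w\le C\rho$, and then $|\nabla w|\le\frac s3\,w/\rho\le C$.
\end{proof}

By \eqref{Garding} and \eqref{Hardy} there is $C_0>0$ with
\begin{equation}\label{DiracHardy}
\frac98\int\frac{|\nabla w|^2}{w^2}|\phi|^2\le\|D\phi\|^2+C_0\|\phi\|^2,\qquad\phi\in C_c^\infty.
\end{equation}
The constant on the left exceeds $1$. This permits an argument of Agmon type, as in Nenciu and Nenciu \cite{NN}.

\begin{proposition}\label{NoSolutions}
If $\lambda>C_0$ and $\psi\in L^2$ satisfies $(D^2+\lambda)\psi=0$ on $\Sigma_\reg$, then $\psi=0$.
\end{proposition}

\begin{proof}
The section $\psi$ is smooth by ellipticity. Pairing the equation with $f^2\psi$, where $f$ is Lipschitz with compact support, gives
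\[
\|D(f\psi)\|^2+\lambda\|f\psi\|^2=\int|\nabla f|^2|\psi|^2 .
\]
We may take $f=\max(w-\eps,0)$, because $w\le C\rho$. By \eqref{DiracHardy},
\[
\frac98\int\frac{f^2}{w^2}|\nabla w|^2|\psi|^2+(\lambda-C_0)\|f\psi\|^2\le\int|\nabla w|^2|\psi|^2 .
\]
The right side is finite since $\nabla w$ is bounded. Letting $\eps\to0$ we get $(\lambda-C_0)\|w\psi\|^2\le0$ by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Give $\Dom_{\max}$ the inner product $\lambda\langle\cdot,\cdot\rangle+\langle D\cdot,D\cdot\rangle$ with $\lambda>C_0$. The elements orthogonal to $\Dom_{\min}$ solve $(D^2+\lambda)\psi=0$, cf.\ \cite[Section~2]{KM}, so they vanish. Thus $\Dom_{\max}=\Dom_{\min}=H^1_0$, and the resolvent is compact by Lemma~\ref{Compact}. Proposition~\ref{NoSolutions} also says that $(D^2+\lambda)C_c^\infty$ is dense in $L^2$, so $D^2$ is essentially self-adjoint.

For open $O\subset\Sigma_\reg$ let $\mathcal N_O(\lambda)$ be the largest dimension of a subspace of $C_c^\infty(O;S\otimes E)$ on which $\|D\phi\|^2-\lambda^2\|\phi\|^2$ is negative definite. Then $\mathcal N_{\Sigma_\reg}(\lambda)$ counts the eigenvalues in $(-\lambda,\lambda)$. By \eqref{Sobolev}, the Dirichlet heat kernels of all smooth relatively compact domains in $\Sigma_\reg$ are at most $Ct^{-n/2}$ for $t\le1$, with one constant \cite[Section~2.4]{Davies}. They dominate the corresponding kernels of $\nabla^*\nabla$ \cite{HSU}. Taking traces at $t=\lambda^{-2}$ and using \eqref{Garding}, we find
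\[
\mathcal N_O(\lambda)\le C\vol(O)\lambda^n,\qquad\lambda\ge1 .
\]
Cover $\Sigma_\reg$ by a smooth relatively compact domain $O_1$ and an open set $O_2$ of small volume, and choose a subordinate partition $\chi_1^2+\chi_2^2=1$. Since $\sum_i\|D(\chi_i\phi)\|^2=\|D\phi\|^2+\sum_i\int|\nabla\chi_i|^2|\phi|^2$, there is $C'$ such that
\[
\mathcal N_{O_1}(\lambda)\le\mathcal N_{\Sigma_\reg}(\lambda)\le\mathcal N_{O_1}(\lambda+C')+\mathcal N_{O_2}(\lambda+C').
\]
Apply the classical Weyl law on $O_1$, and then let $\vol(O_2)\to0$.
\end{proof}

\section{The index}\label{Index}

Smooth functions on $M$ preserve $H^1_0$ and have bounded commutators with $D$. By Theorem~\ref{ThmA} the $\Cl_n$-linear operator is therefore an unbounded Fredholm module over $C(\Sigma)$ in the sense of Baaj and Julg \cite{BJ}. This defines $[D]$.

We use the following form of Spanier--Whitehead duality, see \cite{Atiyah,Kasparov}. Let $W$ be a finite complex. A class in $KO_n(W)$ is zero if, for every finite complex $\Xi$, its slant products with all real vector bundles on $W\times\Xi$ vanish in $KO^{-n}(\Xi)$. Indeed, if $\Xi$ is a dual of $W$, the slant product with one universal class is injective. If $W$ is a compact manifold, every bundle on $W\times\Xi$ is isomorphic to the range of a continuous family of orthogonal projections $p_\xi\in C^\infty(W;\R^{m\times m})$. Its slant product with the class of an unbounded module $D$ as above is the index of the family $p_\xi(D\otimes1)p_\xi$. For us these are the operators $D_{E_\xi}$, where $E_\xi$ is the range of $p_\xi$ with the connection $p_\xi d$.

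Now let $X$ be a closed Riemannian manifold of dimension $n+1$. Let $\bar S\to X$ be a real Dirac bundle \cite[Section~II.5]{LM}, with connection $\bar\nabla$ and Dirac operator $\bar D$. Let $\Omega\subset X$ be open, and suppose that $Y=\partial\Omega=\partial(X\setminus\overline\Omega)$ is an admissible hypersurface, with normal $\nu$ pointing out of $\Omega$. Writing Clifford multiplication as juxtaposition, define on $Y_\reg$
\begin{equation}\label{BoundaryOperator}
P=\nu\sum_{i=1}^ne_i\bar\nabla_{e_i}+\frac H2 .
\end{equation}
This is the Dirac operator of $\bar S|_{Y_\reg}$ for the Clifford multiplication $e\mapsto\nu e$ and the connection $\bar\nabla_e+\frac12(Ae)\nu$, see \cite{Baer}. It is formally self-adjoint, and $P\nu=-\nu P$ because $\sum e_i(Ae_i)=-H$.

A family of Dirac bundles is called continuous if, locally in the parameter, the bundle, its metric, and the Clifford multiplication are fixed, while the connection varies continuously in $C^\infty$.

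\begin{theorem}\label{Perturbation}
Let $\bar S_\xi$, $\xi\in\Xi$, be a continuous family of Dirac bundles on $X$, with $\Xi$ compact and every $\bar D_\xi$ invertible. There are a number $t>0$ and a norm continuous family of bounded self-adjoint operators $V_\xi$ on $L^2(Y;\bar S_\xi)$ such that:
\begin{enumerate}
\item $V_\xi\nu=-\nu V_\xi$;
\item $V_\xi$ commutes with every parallel orthogonal automorphism of $\bar S_\xi$ that commutes or anticommutes with Clifford multiplication;
\item $\|(P_\xi+tV_\xi)\phi\|\ge\|\phi\|$ for all $\phi\in C_c^\infty(Y_\reg;\bar S_\xi)$.
\end{enumerate}
\end{theorem}

We postpone the proof to the next section.

\begin{proof}[Proof of Theorem~\ref{ThmB}]
The hypersurface $Y=\partial\Omega=\Sigma\sqcup N$ is admissible. With the outward normal, the class of its Dirac operator $D^Y$ is $[D]-[N]$. Choose a smooth compact domain $W\subset M$ containing $\overline\Omega$ in its interior. After discarding the components that miss $Y$ and removing small balls disjoint from $\overline\Omega$, we may assume that each component of $W$ has a boundary. We show that $[D^Y]$ vanishes in $KO_n(W)$, that is, that every family $D^Y_{E_\xi}$ as above has index zero. We may assume that near $\partial W$ the metric is a product and the $p_\xi$ do not depend on the normal variable.

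Let $\bar S=P_{\mathrm{Spin}}(W)\times_{\mathrm{Spin}(n+1)}\Cl_{n+1}$, with $\mathrm{Spin}(n+1)$ acting by left multiplication. Let $\beta$ be its grading, and let $\epsilon_0,\dots,\epsilon_n$ be the right multiplications by the generators $v_0,\dots,v_n$ of $\Cl_{n+1}$. These are parallel and orthogonal. Clifford multiplication anticommutes with $\beta$ and commutes with the $\epsilon_a$. Along $Y_\reg$ use frames whose first vector is $\nu$, and identify $\Cl_n$ with the even part of $\Cl_{n+1}$ by $v_i\mapsto v_0v_i$. This identifies the $\Cl_n$-linear spinor bundle of $Y_\reg$ with the even part $\bar S^0$. The Dirac operator becomes \eqref{BoundaryOperator}, the right action of $\Cl_n$ is generated by the $\epsilon_0\epsilon_i$, and the grading is $-\nu\epsilon_0$. The same holds after twisting by $E_\xi$.

Next we form the invertible double, as in \cite[Chapter~9]{BBW}. Let $X$ be the double of $W$. On the second copy of $W$ take $\bar S\otimes E_\xi$ with the same connection and the opposite Clifford multiplication. Glue the two bundles by Clifford multiplication with the outer normal $\mathbf n$ of $W$. The result is a continuous family of Dirac bundles $\bar S_\xi$ on $X$. The $\epsilon_a$ extend to it, and so does $\beta$ if its sign is reversed on the second copy. An element of $\ker\bar D_\xi$ is a pair $\psi_1,\psi_2$ of solutions of the Dirac equation on $W$ with $\psi_2=\mathbf n\psi_1$ on $\partial W$. Green's formula gives
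\[
0=\int_{\partial W}\langle\mathbf n\psi_1,\psi_2\rangle=\int_{\partial W}|\psi_1|^2 .
\]
Hence $\psi_1=\psi_2=0$ by unique continuation, and $\bar D_\xi$ is invertible.

Take $V_\xi$ and $t$ from Theorem~\ref{Perturbation}. By (2), $V_\xi$ preserves the sections of $\bar S^0\otimes E_\xi$ and is $\Cl_n$-linear. By (1) and (2) it is odd. Therefore
\[
D^Y_{E_\xi}+\tau V_\xi,\qquad0\le\tau\le t,
\]
is a homotopy of families of odd $\Cl_n$-linear operators, self-adjoint on $H^1_0$ and with compact resolvent. Locally in $\xi$ they differ from a fixed operator by a norm continuous bounded term, so the index of the family does not depend on $\tau$. By Theorem~\ref{ThmA} the estimate (3) extends from $C_c^\infty$ to the whole domain. So the operators with $\tau=t$ are invertible, and the index is zero.

The statement about the Clifford index follows by mapping $M$ to a point. Complexifying and pairing with $E$ gives $\ind D_E^+=\int_N\hat A(TM)\ch(E)$, by the Atiyah--Singer theorem on $N$. Stokes' theorem on $\Omega$, in the form of Lemma~\ref{Divergence} below, turns this into \eqref{IndexFormula}.
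\end{proof}

\section{The Cauchy operator}\label{Cauchy}

Let $X$, $\Omega$, $Y$ be as in Theorem~\ref{Perturbation}, and put $\Omega_+=\Omega$, $\Omega_-=X\setminus\overline\Omega$. We write $Z$ for the singular set of $Y$ and omit $\xi$ for the time being. Unmarked norms and inner products are those of $L^2(Y)$.

\begin{lemma}\label{Divergence}
Let $\eta$ be a bounded vector field on $\Omega_\pm$ with bounded divergence, smooth up to $Y_\reg$. Then $\int_{\Omega_\pm}\operatorname{div}\eta=\pm\int_{Y_\reg}\langle\eta,\nu\rangle$.
\end{lemma}

\begin{proof}
Multiply $\eta$ by a cutoff that vanishes near $Z$, equals $1$ outside the $\eps$-neighborhood of $Z$, and has gradient $O(1/\eps)$. By (A2) this neighborhood has volume $O(\eps^6)$, so the error tends to zero with $\eps$.
\end{proof}

The volume bound in (A3) implies $\int_Y|f|\le C\|f\|_{W^{1,1}(X)}$ for smooth $f$, by Meyers and Ziemer \cite{MZ}. Applied to $|\psi|^2$, this shows that the restriction $H^1(X)\to L^2(Y)$ is bounded. Its transpose $\phi\mapsto\phi\,\delta_Y$ maps $L^2(Y)$ to $H^{-1}(X)$. So the Cauchy integral
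\[
\Cau\phi=-\bar D^{-1}(\nu\phi\,\delta_Y)
\]
is a bounded operator $L^2(Y)\to L^2(X)$.

Let $\phi\in C_c^\infty(Y_\reg;\bar S)$ and $\psi=\Cau\phi$. Off $\supp\phi$, and in particular near $Z$, the section $\psi$ is smooth and $\bar D\psi=0$. By the theory of layer potentials on smooth hypersurfaces \cite[Chapter~12]{BBW}, $\psi|_{\Omega_\pm}$ is smooth up to $Y_\reg$. Thus $\psi$ and its derivatives are bounded on $\Omega_\pm$. Denote the boundary values by $\psi_\pm$. Since $\bar D\psi=-\nu(\psi_+-\psi_-)\delta_Y$ near regular points, we can write
\begin{equation}\label{Plemelj}
\psi_\pm=K\phi\pm\tfrac12\phi,\qquad K\phi=\tfrac12(\psi_++\psi_-).
\end{equation}

\begin{lemma}
$K$ extends to a bounded operator on $L^2(Y)$.
\end{lemma}

\begin{proof}
Let $k(x,y)$ be the Schwartz kernel of $\bar D^{-1}$. By the Plemelj formula,
\[
K\phi(x)=-\lim_{\eps\to0}\int_{Y\setminus B_\eps(x)}k(x,y)\nu(y)\phi(y)\,d\Haus^n(y),\qquad x\in Y_\reg .
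\]
By (A3), $Y$ is Ahlfors regular and has big pieces of Lipschitz graphs. On such a set, the truncated integral operators defined by the kernel of a classical pseudodifferential operator of order $-1$ with odd principal symbol are uniformly bounded in $L^2$. This is David's theorem \cite{David}, in the variable coefficient form of \cite[Section~3]{HMT}; see also \cite{MMT}. Fatou's lemma finishes the proof.
\end{proof}

The comparison of the Cauchy operator with its adjoint goes back to Kerzman and Stein \cite{KS}, who use the difference. We use the sum, and set
\[
V=\tfrac12(K+K^*).
\]

\begin{lemma}\label{Algebra}
We have $K^*=\nu K\nu$, $V\nu=-\nu V$, and $\|V\phi\|\ge\frac12\|\phi\|$.
\end{lemma}

\begin{proof}
Let $\phi,\phi'\in C_c^\infty(Y_\reg;\bar S)$, $\psi=\Cau\phi$, and $\psi'=\Cau(\nu\phi')$. The vector field dual to $v\mapsto\langle\psi,v\psi'\rangle$ has divergence $\langle\psi,\bar D\psi'\rangle-\langle\bar D\psi,\psi'\rangle=0$ on $\Omega_\pm$. By Lemma~\ref{Divergence} and \eqref{Plemelj},
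\[
0=\langle\psi_\pm,\nu\psi'_\pm\rangle=\bigl\langle K\phi\pm\tfrac12\phi,\ \nu K\nu\phi'\mp\tfrac12\phi'\bigr\rangle .
\]
The difference of these two equations is $\langle K\phi,\phi'\rangle=\langle\phi,\nu K\nu\phi'\rangle$. So $K^*=\nu K\nu$, which gives $V\nu=-\nu V$. Their sum gives $\langle K\phi,K^*\phi'\rangle=\frac14\langle\phi,\phi'\rangle$. Hence
\[
\|V\phi\|^2=\tfrac14\|(K-K^*)\phi\|^2+\langle K\phi,K^*\phi\rangle\ge\tfrac14\|\phi\|^2 .\qedhere
\]
\end{proof}

The next proof rests on the spinorial Reilly formula of Hijazi, Montiel, and Zhang \cite{HMZ}, applied on both sides of $Y$.

\begin{lemma}\label{Positivity}
There is $C_1\geq0$ such that $\langle P\phi,V\phi\rangle\ge-C_1\|\phi\|^2$ for all $\phi\in C_c^\infty(Y_\reg;\bar S)$.
\end{lemma}

\begin{proof}
Write $\bar D^2=\bar\nabla^*\bar\nabla+\mathcal R$ and $P_0=P-H/2$, and let $\psi=\Cau\phi$. From $\bar D\psi=0$ we get
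\[
\tfrac12\Delta|\psi|^2=|\bar\nabla\psi|^2+\langle\mathcal R\psi,\psi\rangle\ \text{ on }\Omega_\pm,\qquad(\bar\nabla_\nu\psi)_\pm=P_0\psi_\pm\ \text{ on }Y_\reg .
\]
Lemma~\ref{Divergence} and \eqref{Plemelj} give
\begin{align*}
\int_{X\setminus Y}\bigl(|\bar\nabla\psi|^2+\langle\mathcal R\psi,\psi\rangle\bigr)&=\langle P_0\psi_+,\psi_+\rangle-\langle P_0\psi_-,\psi_-\rangle\\
&=\langle P_0K\phi,\phi\rangle+\langle P_0\phi,K\phi\rangle=2\langle P_0\phi,K\phi\rangle .
\end{align*}
The last step is an integration by parts on $Y_\reg$, where $K\phi$ is smooth and $\phi$ has compact support. It follows that
\[
\langle P\phi,K\phi\rangle\ge-C_1\|\phi\|^2,\qquad C_1=\tfrac12\sup|\mathcal R|\,\|\Cau\|^2+\tfrac12\sup|H|\,\|K\|.
\]
Now replace $\phi$ by $\nu\phi$. Since
\[
\langle P\nu\phi,K\nu\phi\rangle=-\langle\nu P\phi,K\nu\phi\rangle=\langle P\phi,\nu K\nu\phi\rangle=\langle P\phi,K^*\phi\rangle,
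\]
the same bound holds with $K^*$ in place of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Perturbation}]
Part (1) is contained in Lemma~\ref{Algebra}. An automorphism as in (2) either commutes with both $\bar D$ and $\nu$ or anticommutes with both. So it commutes with $\Cau$ and $K$, and, being orthogonal, with $K^*$.

Locally in the parameter, $\bar D_{\xi'}-\bar D_\xi$ is a bundle endomorphism that tends to zero uniformly as $\xi'\to\xi$. In particular $\|\Cau_{\xi'}\|$ is locally bounded. Moreover,
\[
\Cau_\xi-\Cau_{\xi'}=\bar D_\xi^{-1}(\bar D_{\xi'}-\bar D_\xi)\,\Cau_{\xi'}
\]
tends to zero as an operator $L^2(Y)\to H^1(X)$. Its restriction to $Y$ is $K_\xi-K_{\xi'}$. Thus $V_\xi$ is norm continuous, and $C_1$ can be chosen independent of $\xi$.

Let $t=4C_1+2$. By Lemmas~\ref{Algebra} and~\ref{Positivity},
\[
\langle(P+tV)\phi,V\phi\rangle\ge t\|V\phi\|^2-C_1\|\phi\|^2\ge2\|V\phi\|^2\ge\|\phi\|\,\|V\phi\| .
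\]
This proves (3).
\end{proof}

\section{On the admissibility of variational hypersurfaces}\label{Variational}

In this section $\Sigma$ belongs to one of the classes (I)--(III). For class (II) put $h=0$ in \eqref{Stability}.

\begin{lemma}\label{LocalStability}
Every $x\in\Sigma$ is the center of a ball $B$ such that \eqref{Stability} holds for $f\in C_c^\infty(\Sigma_\reg\cap B)$.
\end{lemma}

\begin{proof}
For class (I) this is the second variation formula. In the other cases the quadratic form in \eqref{Stability} has finite index; for class (II) it is nonnegative on functions of mean zero. The claim is clear at regular points. If it failed at $x\in Z$, we could choose functions on which the form is negative in smaller and smaller balls about $x$, with disjoint supports. The index would then be infinite.
\end{proof}

We quote the following facts from regularity theory. For classes (I) and (II), which almost minimize perimeter, see \cite{Tamanini}, \cite[Part~III]{Maggi}, and \cite{Morgan}. For class (III) they follow from the monotonicity formula and from the sheeting and compactness theorems of Schoen and Simon \cite{SS}, which apply by Lemma~\ref{LocalStability}.

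First, $\vol(\Sigma\cap B_r(x))\le Cr^n$. Second, let $x_j\in\Sigma$, $r_j\to0$, and let $\Sigma_j=r_j^{-1}\exp_{x_j}^{-1}(\Sigma)\subset\R^{n+1}$, where $\exp_{x_j}$ is restricted to a small ball of fixed radius. After passing to a subsequence, there is a closed set $T\subset\R^{n+1}$ of locally finite $\Haus^n$-measure, with $0\in T$, such that:
\begin{enumerate}
\item[(B1)] the regular part of $T$ is dense, and the singular set $T_0$ has Hausdorff dimension at most $n-7$ (it is empty if $n\le6$);
\item[(B2)] every point outside $T$ has a neighborhood that misses $\Sigma_j$ for large $j$;
\item[(B3)] every point of $T\setminus T_0$ has a neighborhood in which, for large $j$, $\Sigma_j$ is a finite nonempty union of disjoint smooth graphs converging to $T$ in $C^1$.
\end{enumerate}

\begin{proposition}\label{Admissible}
Hypersurfaces of the classes \textup{(I)--(III)} are admissible.
\end{proposition}

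Sharper bounds than (A2) are known, see Cheeger and Naber \cite{CN} for minimizers. We include a standard covering argument that treats the three classes together.

\begin{proof}
The mean curvature equals $h$ or a constant, so it is bounded. Choose smooth functions $\chi_a$ on $M$, supported in finitely many of the balls of Lemma~\ref{LocalStability}, with $\sum\chi_a^2=1$ near $\Sigma$. Summing \eqref{Stability} over the $\chi_af$ gives (A1), even with $1$ in place of $2$.

If the second half of (A3) were false, it would fail with $\theta=1/j$ for some $x_j$ and $r_j\le1/j$. By (B1) the limit $T$ has a regular point in $B_{1/2}(0)$, and (B3) gives a contradiction.

If $n\le6$, then $Z=\emptyset$ by (B1) and (B3). Otherwise let $s=n-6$. We claim that there are $\delta,r_1>0$ such that, for $x\in Z$ and $r\le r_1$, the set $Z\cap\overline B_r(x)$ is covered by finitely many balls centered on $Z$ whose radii $t_i$ satisfy
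\begin{equation}\label{Cover}
t_i\ge\delta r,\qquad\sum t_i^s\le\tfrac12r^s .
\end{equation}
If not, the claim fails with $\delta=1/j$ for some $x_j\in Z$ and $r_j\le1/j$. Since $\Haus^s(T_0)=0$, the compact set $T_0\cap\overline B_1(0)$ is covered by finitely many open balls with radii $a_i$ such that $\sum(3a_i)^s\le\frac12$. By (B2) and (B3) these balls cover the singular points of $\Sigma_j$ in $\overline B_1(0)$ for large $j$. Scaling back and moving the centers to $Z$, we obtain a cover with radii $3a_ir_j$, a contradiction.

Now cover $Z$ by finitely many balls of radius $r_1$ centered on $Z$. Given $\eps<r_1$, keep replacing each ball of radius greater than $\eps$ by a cover as in \eqref{Cover}. The radii decrease by a definite factor at each step, and the sum of their $s$-th powers does not increase. We end with a cover whose radii lie in $[\delta\eps,\eps]$, hence with at most $C\eps^{-s}$ balls. This proves (A2).
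\end{proof}

\begin{lemma}\label{Unbounded}
If $A$ is bounded on $\Sigma_\reg$, then $Z=\emptyset$.
\end{lemma}

\begin{proof}
Let $x\in\Sigma$ and take $x_j=x$. The shape operators of the $\Sigma_j$ tend to zero uniformly, so by (B3) each component of $T\setminus T_0$ is an open subset of a hyperplane $\Pi$. It is also closed in $\Pi\setminus T_0$, which is connected by (B1), so it equals $\Pi\setminus T_0$. These hyperplanes are parallel, since otherwise two would meet outside $T_0$. They are locally finite in number because $T$ has locally finite measure. Thus $T_0=\emptyset$, and $x$ is a regular point by (B3).
\end{proof}

\section{Scalar curvature}\label{Scalar}

Let $\Sigma$ be as in Theorem~\ref{ThmC}.

\begin{lemma}
There is $c>0$ such that
\begin{equation}\label{Gap}
\int\bigl(|\nabla f|^2+\tfrac14R_\Sigma f^2\bigr)\ge\int\bigl(c+\tfrac14\sigma\bigr)f^2,\qquad f\in C_c^\infty(\Sigma_\reg).
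\end{equation}
\end{lemma}

\begin{proof}
Let $A_0$ be the trace-free part of $A$. As in \cite{SY79}, inserting \eqref{Gauss} and $H=h$ in \eqref{Stability} gives
\[
\int\bigl(2|\nabla f|^2+R_\Sigma f^2\bigr)\ge\int\bigl(\sigma+|A_0|^2\bigr)f^2 .
\]
So \eqref{Gap} holds with $c$ equal to the infimum of $\frac12\|\nabla f\|^2+\frac14\int|A_0|^2f^2$ over $\|f\|=1$. Suppose $c=0$. By Lemma~\ref{Compact} a minimizing sequence has a subsequence that converges in $L^2$, and the limit is a nonzero constant since $\Sigma_\reg$ is connected. By Fatou's lemma $A_0=0$. Then $A$ is bounded, and Lemma~\ref{Unbounded} contradicts $Z\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
By \eqref{Lich}, Kato's inequality, and \eqref{Gap},
\begin{equation}\label{DiracGap}
\|D_E\phi\|^2\ge c\|\phi\|^2+\tfrac14\bigl\langle(\sigma+4\F^E)\phi,\phi\bigr\rangle
\end{equation}
for $\phi\in C_c^\infty$. These sections form a core by Theorem~\ref{ThmA}.
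\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorD}]
For (1), let $\mathcal A$ be the maximal real $C^*$-algebra of $\pi_1M$. Over a compact domain containing $\overline\Omega$, the Mishchenko bundle is the range of the projection $p=(\chi_a\chi_bg_{ab})\in\mathcal A^{m\times m}$. Here the $g_{ab}$ are transition functions of the universal covering, and $\sum\chi_a^2=1$ is a subordinate partition of unity. The connection $p\,d$ is flat. The Rosenberg index of $N$ is the pairing of $[p]$ with $[N]$, see \cite{Rosenberg}. By Theorem~\ref{ThmB} it equals the pairing with $[D]$, which is the index of $D_p=p(D\otimes1)p$ on the Hilbert module $p(L^2\otimes\mathcal A^m)$.

Since $D$ is essentially self-adjoint and $[D\otimes1,p]$ is bounded, $D_p$ is self-adjoint and regular, and the smooth compactly supported sections form a core. A state $\tau$ of $\mathcal A$ turns these into spinors with values in a flat bundle of Hilbert spaces. The proof of \eqref{DiracGap} applies to such spinors and gives $\tau\langle D_p\phi,D_p\phi\rangle\ge c\,\tau\langle\phi,\phi\rangle$. As $\tau$ is arbitrary, $D_p^2\ge c$, and the index vanishes.

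For (2), suppose first that $n$ is even. Following Llarull \cite{Llarull}, let $E^\pm$ be the pullbacks by $u$ of the half spinor bundles of $\Sph^n$. Their curvatures satisfy $|F^{E^\pm}(e_i,e_j)|\le\frac12|du(e_i)\wedge du(e_j)|$, so $4|\F^{E^\pm}|\le\sigma$. By Theorem~\ref{ThmC} both twisted operators have index zero. The class $\ch(E^+)-\ch(E^-)$ is the pullback of twice a generator of $H^n(\Sph^n;\mathbb Z)$, so by Theorem~\ref{ThmB} the two indices differ by $\pm2\deg(u|_N)$.

If $n$ is odd, pass to $\Sigma\times\Sph^1_L\subset M\times\Sph^1_L$, where $\Sph^1_L$ is the circle of radius $L$. This hypersurface is admissible, and by Fubini's theorem it satisfies \eqref{Gap} with the same $c$ and $\sigma$. Let $\pi:\Sph^n\times\Sph^1\to\Sph^{n+1}$ be a smooth map of degree one such that every $\pi(\cdot,t)$ is $1$-Lipschitz. To obtain one, sweep out $\Sph^{n+1}$ by its parallels during half of the circle, and return from pole to pole along a curve during the other half. Define $E^\pm$ using the map $(x,t)\mapsto\pi(u(x),t/L)$. Then $\sigma+4\F^{E^\pm}\ge-C/L$. By \eqref{DiracGap} both operators are invertible for large $L$, and the degree vanishes as before.
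\end{proof}

\end{document}
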